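\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{mthma}{Theorem~A}
\newtheorem*{mthmb}{Theorem~B}
\newtheorem*{mthmc}{Theorem~C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathsf{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}

\title[Boundary twisting and long positive factorizations]{Boundary twisting and arbitrarily long positive factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the boundary multitwists, with arbitrary exponents, that admit arbitrarily long positive Dehn twist factorizations. On a surface of genus $g\geq 2$, they are the ones whose exponents are all positive, with at most $2g-4$ of them equal to one. Baykur, Monden and Van Horn-Morris had settled the case of equal exponents. We then prove that when the boundary is connected and $g \geq 2$, \emph{every} mapping class with fractional Dehn twist coefficient greater than one is a product of positive Dehn twists, and of arbitrarily many of them. The constant one is optimal in each genus. The corresponding open books therefore support Stein fillable contact structures, whose fillings have unbounded Euler characteristic, and a pseudo-Anosov class on such a surface is right-veering exactly when one of its positive powers is a product of positive Dehn twists.
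\end{abstract}

\maketitle

\section{Introduction}

Write $\Gamma_g^n$ for the mapping class group, relative to the boundary, of the compact connected oriented surface $\Sigma_g^n$ of genus $g$ with boundary components $\delta_1,\dots,\delta_n$. The right-handed Dehn twist about a curve $c$ is denoted by $t_c$. Following \cite{BMV}, a \emph{positive factorization} of $\Phi\in\Gamma_g^n$ is an expression of $\Phi$ as a product of right-handed twists about nonseparating curves. The \emph{length} $\h(\Phi)$ is the supremum of the number of factors in such an expression, with $\h(\Phi)=-\infty$ if there is none.

These factorizations have two geometric readings. A positive factorization of $\Phi$ with $l$ factors gives a Stein filling, of Euler characteristic $2-2g-n+l$, of the contact $3$-manifold supported by the open book with monodromy $\Phi$ \cite{LP,AO,Gi}. A positive factorization of a boundary multitwist $t_{\delta_1}^{k_1}\cdots t_{\delta_n}^{k_n}$ also gives a Lefschetz fibration over the sphere with disjoint sections of self-intersections $-k_1,\dots,-k_n$. In both settings, $\h=+\infty$ means that the boundary data put no bound on the size of the $4$-manifold.

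The first classes of infinite length were found by Baykur and Van Horn-Morris \cite{BV2}, building on \cite{BKM,BV1}, and Dalyan, Korkmaz and Pamuk brought the genus down \cite{DKP}. For $g\geq2$ and $\Delta=t_{\delta_1}\cdots t_{\delta_n}$, Baykur, Monden and Van Horn-Morris \cite[Theorems~A and~B]{BMV} proved that $\h(\Delta)=+\infty$ if and only if $n\leq 2g-4$. They also showed, for every $n$, that $\Delta^k$ with $k\geq2$ and $\Delta\,t_a$ with $a$ nonseparating have infinite length. No class has infinite length when $g\leq1$ and $n \geq 1$ \cite[Theorem~C]{BMV}. Two questions are left open by this work.

\smallskip
\noindent\textbf{Q1} \textit{Which boundary multitwists have infinite length when the exponents are allowed to differ?}

\smallskip
\noindent\textbf{Q2} \textit{Does enough twisting along the boundary force an arbitrary mapping class to have infinite length, or at least a positive factorization? If so, how much is needed?}

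\smallskip
Our first theorem answers Q1.

\begin{mthma}
Let $g\geq2$, $n\geq1$ and $k_1,\dots,k_n\in\Z$. Then
\[
\h\big(t_{\delta_1}^{k_1}\cdots t_{\delta_n}^{k_n}\big)=+\infty \quad\text{in } \Gamma_g^n
\]
if and only if every $k_i$ is positive and at most $2g-4$ of the $k_i$ are equal to $1$.
\end{mthma}

Thus, among genus-$g$ Lefschetz fibrations with irreducible fibers and disjoint sections of prescribed negative self-intersections, only the number of $(-1)$-sections decides whether the Euler characteristic is bounded. The necessity of the conditions follows from \cite{BMV} by capping off boundary components. Our contribution is their sufficiency.

The second theorem replaces the twist $t_a$ in $\Delta\,t_a$ by any class that moves a single arc to the right, regardless of how far to the left it moves other arcs.

\begin{mthmb}
Let $g\geq2$ and $n\geq1$, and view $\Sigma_g^n$ as the union of $\Sigma_g^1$ and a sphere with $n+1$ holes. Suppose that $\Psi\in\Gamma_g^1$ moves some arc strictly to the right, that is, $\Psi^{-1}$ is not right-veering. Then
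\[
\h\big(t_{\delta_1}^{k_1}\cdots t_{\delta_n}^{k_n}\,\Psi\big)=+\infty\qquad\text{for all } k_1,\dots,k_n\geq1 .
\]
\end{mthmb}

For connected boundary this gives a sharp answer to Q2. Let $\tau(\Phi)$ be the fractional Dehn twist coefficient of $\Phi\in\Gamma_g^1$, as in \cite{HKM1}.

\begin{mthmc}
Let $g\geq2$.
\begin{enumerate}
\item If $\Phi\in\Gamma_g^1$ has $\tau(\Phi)>1$, or if $\Phi$ is pseudo-Anosov and $\tau(\Phi)\geq1$, then $\h(\Phi)=+\infty$. In particular, the supported contact structure is Stein fillable, and its Stein fillings have unbounded Euler characteristic.
\item There is a class $\Phi\in\Gamma_g^1$ with $\tau(\Phi)=1$ that is not a product of right-handed Dehn twists.
\item A pseudo-Anosov class $\Phi\in\Gamma_g^1$ is right-veering if and only if $\Phi^m$ has a positive factorization for some $m\geq1$.
\end{enumerate}
\end{mthmc}

The closest earlier result is due to Honda, Kazez and Mati\'c \cite[Theorem~1.2]{HKM2}. For pseudo-Anosov $\Phi$ with $\tau(\Phi)\geq1$, they show that the contact structure is a perturbation of a taut foliation, and hence weakly fillable and universally tight. They also show that on the one-holed torus there are pseudo-Anosov classes with arbitrarily large $\tau$ and no positive factorization, so the hypothesis $g\geq2$ is needed in part~(1). Stein fillability was known for right-veering periodic monodromies \cite{CH}, and positive factorizations were known for pseudoperiodic classes under conditions on their twisting and screw numbers \cite{Po}. See \cite{EV} for a survey of the monoids involved. To our knowledge, no lower bound on $\tau$ alone was known to imply the existence of even one positive factorization. Part~(1) has no literal analogue for disconnected boundary; see Section~\ref{Sec:further}.

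\smallskip
The proofs combine three ingredients.

\noindent\textbf{1.} \textit{Inequalities in place of relations.} We work with the order defined by positive factorizations. The conjugation trick behind the examples of \cite{BKM,DKP} becomes an inequality for a word of four letters, which moves any number of twists from one curve to another (Lemma~\ref{transfer}).

\noindent\textbf{2.} \textit{Adding boundary components and genus.} The daisy relation, the star relation and an inequality on the eight-holed torus produce all the multitwists of Theorem~A from one computation in genus $2$ and one in genus $3$.

\noindent\textbf{3.} \textit{Moving arcs by positive twists.} We show that a class which moves some arc to the right is the product of a positive class and a class fixing a nonseparating arc (Theorem~\ref{reduction}). The second factor may be very negative, but one boundary twist and one twist taken from the first factor compensate for it.

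\smallskip
Section~\ref{Sec:multi} develops the inequalities and applies them to boundary multitwists. Section~\ref{Sec:arcs} contains the argument with arcs. In Section~\ref{Sec:final} we deduce the three theorems and end with some consequences and questions.

\section{Boundary multitwists with mixed exponents}\label{Sec:multi}

Mapping classes act from right to left. We use the braid and chain relations and the change of coordinates principle as in \cite{FM}.

\subsection{Preliminary inequalities}

Let $\Sigma$ be a compact connected oriented surface with boundary. Call a mapping class \emph{positive} if it has a positive factorization, possibly empty, and write
\[
\Phi\succeq\Psi\quad\text{if }\Phi\Psi^{-1}\text{ is positive.}
\]
Positive classes form a monoid that is invariant under conjugation. So $\succeq$ is transitive, and $\Phi\succeq\Psi$ and $\Phi'\succeq\Psi'$ imply $\Phi\Phi'\succeq\Psi\Psi'$. In particular, a positive word is $\succeq$ any word obtained from it by deleting letters. If $\Phi\succeq t_a^N$ for a nonseparating curve $a$ and all $N\geq 0$, then $\h(\Phi)=+\infty$.

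A nonseparating curve stays nonseparating in any larger connected surface. Hence inequalities persist when the surface is enlarged, and capping off boundary components does not decrease $\h$. A curve that bounds a pair of pants together with a nonseparating curve and a component of $\partial\Sigma$ is itself nonseparating, as one sees by capping off that component.

The first lemma is a short form of the mechanism used in \cite{BKM,DKP}.

\begin{lemma}\label{transfer}
Let $x,y$ be disjoint curves, and let $b$ meet each of them transversely in one point. Then $t_bt_xt_yt_b\succeq (t_y t_x^{-1})^m$ for every $m\in\Z$.
\end{lemma}

\begin{proof}
All three curves are nonseparating. Put $w=t_bt_xt_yt_b=t_bt_yt_xt_b$. Since $t_xt_b(x)=b$ and $t_bt_y(b)=y$, we have $w(x)=y$. Therefore $w\,t_x^mt_y^{-m}=t_y^m\,w\,t_y^{-m}$, which is positive.
\end{proof}

\begin{lemma}\label{dominate}
Let $T\subset\Sigma$ be a connected subsurface of genus $h\geq1$ with two boundary curves $a,a'$, both nonseparating in $\Sigma$. Put $D=t_at_{a'}$.
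\begin{enumerate}
\item $D\succeq t_c^4$ for every curve $c$ that is nonseparating in $T$.
\item If $\Psi$ is supported in $T$, then $D^N\succeq\Psi\succeq D^{-N}$ for all large $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $c=c_1$ to a chain $c_1,\dots,c_{2h+1}$ with regular neighborhood $T$. The chain relation gives $D=(t_{c_1}\cdots t_{c_{2h+1}})^{2h+2}\succeq t_c^4$. The mapping class group of $T$ is generated by $t_a$, $t_{a'}$ and the twists about its nonseparating curves \cite[Section~4.4]{FM}. Each such generator $s$ satisfies $D\succeq s\succeq s^{-1}$. If $\Psi$ is a word of length at most $N$ in the generators and their inverses, it follows that $D^N\succeq\Psi^{\pm1}$.
\end{proof}

Let $\alpha$ be a properly embedded nonseparating arc in $\Sigma_g^1$, whose boundary we call $\delta$. A regular neighborhood of $\alpha\cup\delta$ is a pair of pants, bounded by $\delta$ and two nonseparating curves $a,a'$. We write $S_\alpha\cong\Sigma_{g-1}^2$ for the closure of its complement and set
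\[
D_\alpha=t_at_{a'}.
\]
The next statement is a variant, for all $g\geq2$, of the genus-$2$ relation of \cite{DKP}.

\begin{proposition}\label{pump}
Let $g\geq2$, let $\alpha$ be a nonseparating arc in $\Sigma_g^1$, and let $b$ be a curve meeting $\alpha$ transversely in one point. Then $t_\delta t_b\succeq D_\alpha^N$ for all $N\geq0$.
\end{proposition}

\begin{proof}
We may assume that $b\cap S_\alpha$ is one arc from $a$ to $a'$. All such arcs are equivalent under homeomorphisms of $S_\alpha$. So there is a chain $c_1,\dots,c_{2g}$ with $c_{2g}=b$ such that $S_\alpha$ is a regular neighborhood of $c_1\cup\dots\cup c_{2g-1}$. Put $c=c_{2g-1}$ and $\rho=t_{c_{2g}}\cdots t_{c_1}t_{c_1}\cdots t_{c_{2g}}$. The usual recursion for the full twist in the braid group reads
\[
(t_{c_1}\cdots t_{c_{2g}})^{2g+1}=\rho\,(t_{c_1}\cdots t_{c_{2g-1}})^{2g}=\rho D_\alpha .
\]
By the chain relation, the square of this element is $t_\delta$. Using $\rho\succeq t_bt_c$ for the first copy of $\rho$ and $\rho\succeq t_b^2$ for the second, we get
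\[
t_\delta t_b=\rho D_\alpha\,\rho D_\alpha\,t_b\succeq (t_bt_ct_at_b)(t_bt_at_{a'}t_b).
\]
The curves $a,a',c$ are disjoint and each meets $b$ once. Lemmas~\ref{transfer} and~\ref{dominate}(1) now give
\[
t_\delta t_b\succeq (t_at_c^{-1})^{4N}(t_{a'}t_a^{-1})^{2N}=D_\alpha^{2N}t_c^{-4N}\succeq D_\alpha^N.\qedhere
\]
\end{proof}

We recall the \emph{daisy relation} \cite{PV,EMV,BKM}. In a holed sphere with boundary curves $z_0,z_1,\dots,z_p$, $p\geq2$, there are curves $z_1',\dots,z_p'$ such that $z_i'$ bounds a pair of pants with $z_0$ and $z_i$, and
\begin{equation}\label{daisy}
t_{z_0}^{\,p-2}\,t_{z_1}\cdots t_{z_p}=t_{z_1'}\cdots t_{z_p'}.
\end{equation}
After a change of coordinates, $z_p'$ can be any given curve that bounds a pair of pants with $z_0$ and $z_p$. The case $p=3$ is the lantern relation. The following use of \eqref{daisy} is taken from \cite[Section~3.2]{BMV}.

\begin{lemma}\label{split}
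Suppose that a component $\delta$ of $\partial\Sigma$ bounds a pair of pants $P$ with nonseparating curves $x,x'$. Glue to $\delta$ a holed sphere $P'$ with boundary $\delta,\eta_1,\dots,\eta_l$, where $l \geq 1$, and put $E=t_\delta^{-1}t_{\eta_1}\cdots t_{\eta_l}$. Then $E$ commutes with every class supported in $\Sigma$, and
\[
t_x^{\,l-1}t_{x'}\,E=t_{x_1}\cdots t_{x_l},
\]
where $x_j$ is a nonseparating curve that bounds a pair of pants in $P\cup P'$ with $x$ and~$\eta_j$.
\end{lemma}

\begin{proof}
The first claim is clear. For the second, apply \eqref{daisy} in $P\cup P'$ with $p=l+1$, $z_0=x$, $z_j=\eta_j$ for $1\leq j\leq l$, $z_p=x'$ and $z_p'=\delta$.
\end{proof}

When $\Sigma$ has several boundary components, a single boundary twist is not positive in our sense. Raising its exponent therefore needs an argument.

\begin{lemma}\label{raise}
Let $T\subset\Sigma$ be a two-holed torus whose boundary curves $d,e$ are nonseparating in $\Sigma$, and put $D=t_dt_e$. Let $\eta_1,\dots,\eta_l$ be components of $\partial\Sigma$. Suppose that for each $j$, the curves $d,\eta_j,d_j$ bound a pair of pants that meets $T$ only along $d$. If
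\[
\Theta\succeq D^N\,t_{d_1}\cdots t_{d_l}\qquad\text{for all }N\geq 0,
\]
then $\h(\Theta\,t_{\eta_1}^{m_1}\cdots t_{\eta_l}^{m_l})=+\infty$ for all $m_1,\dots,m_l\geq0$.
\end{lemma}

\begin{proof}
Fix $j$ and write $\eta=\eta_j$. We claim that
\begin{equation}\label{raiseclaim}
D^{2m}\,t_{d_j}t_\eta^m\succeq1\qquad\text{for all }m\geq0.
\end{equation}
This is clear for $m=0$, so let $m\geq1$. The union of $T$ and the given pair of pants is a three-holed torus with boundary $d_j,e,\eta$. Choose curves $x,y$ that cut $T$ into two pairs of pants, bounded by $(x,y,d)$ and $(x,y,e)$. Then choose $z$ so that $x,y,z$ cut the three-holed torus into pairs of pants bounded by $(x,y,e)$, $(x,z,\eta)$ and $(y,z,d_j)$. Let $b$ be a curve in it that meets each of $x,y,z$ once. The star relation \cite{Ge} and Lemma~\ref{transfer} give
\[
t_{d_j}t_et_\eta=(t_xt_yt_zt_b)^3\succeq t_bt_xt_zt_b\succeq (t_zt_x^{-1})^{m-1}.
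\]
The curves $\eta,z,y,e$ bound a four-holed sphere. Since $z,y,e$ are nonseparating, so are the three interior curves of its lantern relation, and $t_\eta t_zt_yt_e\succeq1$. The curves $d_j,e,\eta,x,y,z$ are disjoint, so
\[
t_e^m(t_xt_y)^{m-1}\,t_{d_j}t_\eta^m=(t_{d_j}t_et_\eta)(t_xt_\eta t_yt_e)^{m-1}\succeq(t_\eta t_zt_yt_e)^{m-1}\succeq1 .
\]
We have $D\succeq t_e$, and $D\succeq t_xt_y$ by the chain relation in $T$. This proves \eqref{raiseclaim}.

The twists $t_{\eta_j}$ are central, and $D$ commutes with every $t_{d_j}$. With $M=2\sum m_j$ we conclude that, for every $N\geq0$,
\[
\Theta\,t_{\eta_1}^{m_1}\cdots t_{\eta_l}^{m_l}\succeq D^{N+M}\prod_{j=1}^l t_{d_j}t_{\eta_j}^{m_j}=D^N\prod_{j=1}^l D^{2m_j}t_{d_j}t_{\eta_j}^{m_j}\succeq D^N.\qedhere
\]
\end{proof}

\subsection{A multitwist with one exponent equal to two}

Theorem~A will be deduced from the following extremal case.

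\begin{thm}\label{extremal}
Let $g\geq2$, label the boundary components of $\Sigma_g^{2g-3}$ by $\varepsilon,\delta_1,\dots,\delta_{2g-4}$, and put $\Theta_g=t_\varepsilon^2\,t_{\delta_1}\cdots t_{\delta_{2g-4}}$. There are nonseparating curves $d,e,d',u,u'$ with the following properties. The curves $d,e$ bound a two-holed torus $T$. Each of the triples $(d,d',\varepsilon)$ and $(u,u',\varepsilon)$ bounds a pair of pants whose interior is disjoint from $T$. Finally,
\[
\Theta_g\succeq (t_dt_e)^N\,(t_d^Nt_{d'})\,(t_u^Nt_{u'})\qquad\text{for all }N\geq0 .
\]
\end{thm}

The five curves need not be distinct. We prepare the proof with two lemmas, one to start an induction on the genus and one for the inductive step.

View $\Sigma_3^2$ as the double cover of a disk branched at eight points, and let $c_1,\dots,c_7$ be the chain lying over the segments between consecutive points. Let $T$ be a regular neighborhood of $c_1\cup c_2\cup c_3$, with boundary curves $d,e$. Put $u=c_5$, $v=c_7$ and
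\[
F=t_dt_et_ut_v .
\]
The cover is trivial over the complement of the image of $T\cup u\cup v$. Hence the complement of $T$, cut along $u$ and $v$, consists of two four-holed spheres. We label them $Q$, with boundary $(d,u,v,\beta)$, and $Q'$, with boundary $(e,u,v,\beta')$, where $\beta,\beta'$ are the components of $\partial\Sigma_3^2$.

\begin{lemma}\label{genus3}
In $\Gamma_3^2$ we have $t_\beta t_{\beta'}\succeq F^N$ for all $N\geq0$.
\end{lemma}

\begin{proof}
Write $t_i=t_{c_i}$ and $D=t_dt_e=(t_1t_2t_3)^4$, and let
\[
X=(t_4t_3t_2t_1)(t_5t_4t_3t_2)(t_6t_5t_4t_3)(t_7t_6t_5t_4).
\]
As a braid, $X$ exchanges the first four strands with the last four by one positive crossing of the two bunches. The full twist on eight strands is $D'X^2D$, where $D'=XDX^{-1}$ is the full twist on the last four. The chain relation therefore gives $t_\beta t_{\beta'}=XDXD$. This element is central, so
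\[
t_\beta t_{\beta'}=(t_4^{-1}X)\,D\,X\,D\,t_4 .
\]
Deleting letters, we find
\[
t_4^{-1}X\succeq t_6t_5t_4t_3t_7t_6=(t_6t_5t_7t_6)\,t_4t_3,\qquad X\succeq t_4\,(t_4t_3t_5t_4)\,t_4 .
\]
Together with $D\succeq t_d$, this yields
\[
t_\beta t_{\beta'}\succeq(t_6t_5t_7t_6)(t_4t_3t_dt_4)(t_4t_3t_5t_4)(t_4t_dt_et_4).
\]
The curves $c_3,c_5,c_7,d,e$ are disjoint, and $c_4$ meets each of $d,e$ once. By Lemmas~\ref{transfer} and~\ref{dominate}(1),
\begin{align*}
t_\beta t_{\beta'}&\succeq(t_7t_5^{-1})^N(t_dt_3^{-1})^{6N}(t_5t_3^{-1})^{2N}(t_et_d^{-1})^{3N}\\
&=F^ND^{2N}t_3^{-8N}\succeq F^N.\qedhere
\end{align*}
\end{proof}

The inductive step embeds a relation on a holed torus and cancels old boundary twists against two of its factors. This is an instance of the breeding technique of \cite{Bay,BH}. Positive factorizations of the boundary multitwist of the eight-holed torus go back to \cite{KO}. We derive the form that we need.

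\begin{lemma}\label{eight}
Let $W$ and $W'$ be six-holed spheres with boundaries $(\delta,\delta',d,e,x,y)$ and $(\delta,\delta',\eta_1,\eta_2,\eta_3,\eta_4)$. Let $Y$ be the eight-holed torus obtained by gluing them along $\delta$ and $\delta'$. There are nonseparating curves $x^*,y^*$ in $Y$ such that $(\eta_1,\eta_2,d,e,x^*,y^*)$ bounds a six-holed sphere and
\[
t_dt_et_xt_y\,t_{\eta_1}t_{\eta_2}t_{\eta_3}t_{\eta_4}\succeq t_{x^*}t_{y^*}\,t_\delta t_{\delta'} .
\]
\end{lemma}

\begin{proof}
We build a model of $Y$. Take a two-holed torus that is a regular neighborhood of a chain $p,b,q$. Its boundary multitwist is $(t_pt_bt_q)^4\succeq(t_p^3t_q)(t_q^3t_p)$, and $p\cup q$ cuts it into two pairs of pants. Apply Lemma~\ref{split} with $l=4$ to both boundary components, using $t_p^3t_q$ for the first and $t_q^3t_p$ for the second. Call the new boundary components $a_1,\dots,a_4$ and $b_1,\dots,b_4$. The boundary multitwist $\Delta$ of the resulting eight-holed torus satisfies
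\[
\Delta\succeq(t_{p_1}\cdots t_{p_4})(t_{q_1}\cdots t_{q_4}),
\]
where $(p,a_i,p_i)$ and $(q,b_i,q_i)$ bound pairs of pants. The curves $p_i$ and $q_j$ lie on different sides of $p\cup q$, so their twists commute and
\[
\Delta\succeq(t_{p_1}t_{q_1})(t_{p_2}t_{q_2}).
\]
The pair $p_i\cup q_i$ cuts the model into two six-holed spheres. The one containing $q$ contains $b_i$ and the three curves $a_j$ with $j\neq i$. Hence there is an orientation-preserving homeomorphism from the model to $Y$ with
\[
(p_2,q_2)\mapsto(\delta,\delta'),\quad (a_3,a_4,a_1,b_2)\mapsto(d,e,x,y),\quad (a_2,b_1,b_3,b_4)\mapsto(\eta_1,\dots,\eta_4).
\]
Let $x^*,y^*$ be the images of $p_1,q_1$. The six-holed sphere bounded by $p_1$, $q_1$, $a_2$, $a_3$, $a_4$, $b_1$ is carried to the required one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extremal}]
Let $g=2$, and take $\alpha,b$ as in Proposition~\ref{pump}. The chain relation gives $t_\varepsilon\succeq t_b$, so $t_\varepsilon^2\succeq D_\alpha^N$ for all $N$. We can take $T=S_\alpha$, $u=d=a$ and $u'=d'=e=a'$.

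For $g\geq3$ we prove the following by induction.

\smallskip
\noindent$(*_g)$ \textit{There are nonseparating curves $x,y$ which bound a six-holed sphere together with $d$, $e$ and two of the $\delta_i$, such that $\Theta_g\succeq F^N\,t_{d'}t_{u'}\,t_xt_y$ for all $N\geq0$.}
\smallskip

\noindent Here $T,d,e,u,v,F$ are as in Lemma~\ref{genus3}. The curves $d',u'$ are defined in the first step, and the surface is only enlarged after that.

To obtain $\Sigma_3^3$, glue a pair of pants with boundary $(\beta,\varepsilon,\delta_1)$ to $\Sigma_3^2$ and put $\delta_2=\beta'$. Its union with $Q$ is a five-holed sphere, in which \eqref{daisy} with $z_0=\varepsilon$ reads
\[
t_\varepsilon^2\,t_dt_ut_v\,t_{\delta_1}=t_{d'}t_{u'}t_{v'}\,t_\beta .
\]
The curves $d',u',v'$ bound pairs of pants with $\varepsilon$ and with $d,u,v$, respectively. They are nonseparating, and they are disjoint from $d,e,u,v$. By Lemma~\ref{genus3},
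\[
\Theta_3=t_\beta t_{\beta'}\cdot t_\varepsilon^2t_{\delta_1}t_\beta^{-1}\succeq F^{N+2}\,t_\varepsilon^2t_{\delta_1}t_\beta^{-1}\succeq F^{N+1}t_{d'}t_{u'}t_{v'}\succeq F^Nt_{d'}t_{u'}\,t_{v'}t_v .
\]
Gluing the four-holed sphere bounded by $(d,u,v',\delta_1)$ to $Q'$ along $u$ gives a six-holed sphere bounded by $(\delta_1,\delta_2,d,e,v',v)$. So $(*_3)$ holds with $x=v'$ and $y=v$.

Assume $(*_g)$. Let $W$ be the six-holed sphere in it, and let $\delta,\delta'$ be the two boundary components of the surface that $W$ contains. Glue on $W'$ as in Lemma~\ref{eight}. This raises the genus by one and the number of boundary components by two. Since $F\succeq t_dt_e$,
\begin{align*}
\Theta_{g+1}&=\Theta_g\cdot t_{\eta_1}\cdots t_{\eta_4}(t_\delta t_{\delta'})^{-1}\\
&\succeq F^Nt_{d'}t_{u'}\cdot t_dt_et_xt_y\,t_{\eta_1}\cdots t_{\eta_4}(t_\delta t_{\delta'})^{-1}
\succeq F^Nt_{d'}t_{u'}\,t_{x^*}t_{y^*}.
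\end{align*}
This is $(*_{g+1})$.

Finally, $(*_g)$ gives $\Theta_g\succeq F^{2N}t_{d'}t_{u'}\succeq(t_dt_e)^N(t_d^Nt_{d'})(t_u^Nt_{u'})$, because $u$ is disjoint from $d'$.
\end{proof}

\section{Mapping classes that move an arc to the right}\label{Sec:arcs}

Throughout this section $g\geq2$ and the surface is $\Sigma_g^1$, with boundary $\delta$. Our goal is the following.

\begin{thm}\label{reduction}
Suppose that $\Psi\in\Gamma_g^1$ moves some arc strictly to the right. Then there are a nonseparating arc $\alpha$ and a curve $b$ meeting it transversely in one point such that
\[
\Psi=P\,\Psi_0,\qquad\text{where }P\succeq t_b\text{ and }\Psi_0\text{ is supported in }S_\alpha .
\]
\end{thm}

We have to find $\alpha$ and a positive class carrying $\alpha$ to $\Psi(\alpha)$, with the correct amount of twisting at the boundary. A positive class cannot move either end of an arc to the left, so both ends have to be controlled. We do this by using arcs whose two ends are close to each other.

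\subsection{Ends and gaps of arcs}

We use the Nielsen--Thurston action; see \cite{SW,HKM1}. Give the interior $S$ of $\Sigma_g^1$ a complete hyperbolic metric with one cusp, and let $\bar S$ be the closed surface obtained by filling in the cusp. Identify the universal cover of $S$ with the upper half-plane, with $\infty$ a parabolic fixed point. A class in $\Gamma_g^1$ has a representative that is the identity near the cusp, and this has a unique lift that is the identity on a horoball at $\infty$. The boundary values of these lifts define an action of $\Gamma_g^1$ on $\R$ by increasing homeomorphisms. We orient and scale $\R$ so that $t_\delta(x)=x+1$. For an observer leaving the cusp, larger values then lie to the right.

From now on an \emph{arc} is a complete simple geodesic in $S$ with both ends in the cusp. Arcs correspond to isotopy classes of essential properly embedded arcs in $\Sigma_g^1$. The \emph{ends} of an arc $\mu$ are the points of $\R$ that are joined to $\infty$ by a lift of $\mu$. They form a set $\cE(\mu)$, which is the union of two cosets of $\Z$. An end determines its arc. A class $\Psi$ is right-veering when $\Psi(u)\geq u$ for every end $u$ of every arc, and the hypothesis of Theorem~\ref{reduction} says that $\Psi(u)>u$ for some end $u$.

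For a nonseparating arc $\alpha$ and a class $\Psi_0\in\Gamma_g^1$,
\begin{equation}\label{stab}
\Psi_0\text{ is supported in }S_\alpha\iff\Psi_0\text{ fixes an end of }\alpha ,
\end{equation}
and in that case $\Psi_0$ fixes all of $\cE(\alpha)$. Indeed, the preferred lift of a map supported in $S_\alpha$ fixes every lift of $\alpha$ that starts at $\infty$. Conversely, a class fixing an end preserves $\alpha$ with its orientation. In the mapping class group of the punctured surface, it then agrees with a class $\Psi_1$ supported in $S_\alpha$. So it equals $t_\delta^j\Psi_1$ for some $j$, and the fixed end forces $j=0$.

Each arc $\mu$ closes up to a simple loop in $\bar S$. Square brackets denote classes in $H_1(\bar S;\Z/2)$. Recall that a family of disjoint arcs has connected complement exactly when their classes are linearly independent.

Let $A$ be a nonempty finite family of disjoint arcs. A \emph{corner} of $A$ is a component of $\R\setminus\bigcup_{\mu\in A}\cE(\mu)$. Each component of $S\setminus A$ has a metric completion with geodesic sides and finitely many spikes running into the cusp. A corner determines one of these spikes, and we say that it \emph{opens into} the corresponding component. The corners of a single arc are called its \emph{gaps}. Let $\cI$ be the set of gaps of nonseparating arcs, and write $\alpha_I$ for the arc of $I\in\cI$. The group $\Gamma_g^1$ acts on $\cI$.

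The next two lemmas supply members of $\cI$ inside a given corner.

\begin{lemma}\label{loop}
Let $C$ be a corner of $A$ that opens into the component $R$, and let $z\subset R$ be a simple closed curve with $[z]\neq0$. Assume that the endpoints of $C$ belong to different arcs, or that $[z]$ is not the class of a member of $A$. Then there is $I\in\cI$ such that $\bar I\subset C$, the arc $\alpha_I$ is disjoint from $A$, and $[\alpha_I]=[z]$.
\end{lemma}

\begin{proof}
Join $z$ to the cusp by a simple ray in $R$ that runs out of the spike of $C$. The boundary of a regular neighborhood of the union consists of a copy of $z$ and a simple proper line of class $[z]$. This line is essential. Straighten it in the completion of $R$ to a geodesic from the spike of $C$ to itself. If the geodesic were a side of $R$, it would be a member of $A$ of class $[z]$ that forms both sides of the spike. Either assumption excludes this. So the geodesic lies in $R$, and its two ends in $C$ bound the desired gap.
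\end{proof}

\begin{lemma}\label{room}
Let $\mu\neq\nu$ be disjoint arcs, and let $C$ be a corner of $\{\mu,\nu\}$ with one endpoint in $\cE(\mu)$ and the other in $\cE(\nu)$. The component $R$ into which $C$ opens contains a simple closed curve $z$ with $[z]\neq0$. If $[\mu]=[\nu]$, one can arrange that $[z]\notin\{0,[\mu]\}$.
\end{lemma}

\begin{proof}
Let $V$ be a regular neighborhood in $\bar S$ of the union of the two loops. If the ends of $\mu$ and $\nu$ alternate, then $V$ is a one-holed torus and $[\mu]\neq[\nu]$. In this case $R$ has genus $g-1\geq1$, and we are done.

Otherwise $V$ is a pair of pants. Two of its boundary curves are parallel to $\mu$ and $\nu$. The third one, $z_0$, has class $[\mu]+[\nu]$, and it is the one facing $C$. If $[\mu]\neq[\nu]$, take $z=z_0$. If $[\mu]=[\nu]$, then $z_0$ separates $\bar S$, and the side not containing $V$ lies in $R$. That side is not a disk, since $\mu$ and $\nu$ are not isotopic. So $R$ contains curves $z,z'$ that meet once. As $z'$ misses $\mu$, we have $[z]\notin\{0,[\mu]\}$.
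\end{proof}

\subsection{Moving gaps by positive classes}

For $I,J\in\cI$, write $I\to J$ if there are a curve $b$ meeting $\alpha_I$ transversely in one point and a class $P\succeq t_b$ with $P(I)=J$. Such a curve $b$ is nonseparating, so $P$ is positive and the relation is transitive. Moreover,
\begin{equation}\label{precompose}
\text{if $Q$ is positive and } Q(I)\to J,\text{ then } I\to J,
\end{equation}
because $P\succeq t_b$ implies $PQ\succeq t_bQ=Q\,t_{Q^{-1}(b)}\succeq t_{Q^{-1}(b)}$.

\begin{lemma}\label{move}
Let $I=(x,y)$ and $J=(x',y')$ be gaps of disjoint nonseparating arcs $\alpha$ and $\beta$. Then $I\to J$ in each of the following cases:
\begin{enumerate}
\item $x<x'<y<y'<x+1$;
\item $x<y<x'<y'<x+1$ and $[\alpha]\neq[\beta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Truncate $\alpha$ and $\beta$ at a short horocycle around the cusp. The intervals $[x,x']$ and $[y,y']$ determine disjoint segments of this horocycle. Together with the truncated arcs, they form a simple closed curve $b$. Orient $\alpha$ so that it leaves the cusp at $x$ and returns at $y$. The first segment lies on the right of $\alpha$ and the second on its left. After pushing $b$ slightly to the left of the truncated $\alpha$, it meets $\alpha$ once, on the horocycle at $x$.

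The line $t_b(\alpha)$ leaves the cusp at $x$, turns right along the horocycle to $x'$, follows $\beta$ to $y'$, and moves along the horocycle to $y$. It then runs backwards along $\alpha$ and forwards along $\alpha$ into the cusp. The backtracking cancels, so the lift that starts at $\infty$ terminates at $x'$. Thus $t_b(x)=x'$. It follows that $t_b(\alpha)=\beta$ and $t_b(I)=J$.

(2) The complement of $\alpha\cup\beta$ is connected, and $I,J$ are corners of $\{\alpha,\beta\}$. Join their spikes by a simple line in the complement, and straighten it to a geodesic $\mu$. It is not a side, since both sides at $I$ are copies of $\alpha$ and both sides at $J$ are copies of $\beta$. So $\mu$ is disjoint from $\alpha$ and $\beta$, and it has a gap $K=(u,v)$ with $u\in I$ and $v\in J$. It is nonseparating, because its ends alternate with those of $\alpha$. We have
\[
x<u<y<v<x+1\qquad\text{and}\qquad u<x'<v<y'<u+1 .
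\]
By (1), $I\to K\to J$.
\end{proof}

Let $u$ be an end of an arc $\mu$, which may be separating. Let $G^-$ and $G^+$ be the gaps of $\mu$ immediately to the left and to the right of $u$. Define
\[
\cI^\pm(u)=\{\,I\in\cI \;:\; \bar I\subset G^\pm\text{ and }\alpha_I\text{ is disjoint from }\mu\,\}.
\]
Clearly $\Psi(\cI^\pm(u))=\cI^\pm(\Psi(u))$ for every $\Psi\in\Gamma_g^1$. The next lemma is the main step. The two arcs in it may intersect each other any number of times.

\begin{lemma}\label{cross}
If $I\in\cI^-(u)$ and $J\in\cI^+(u)$, then $I\to J$.
\end{lemma}

\begin{proof}
All gaps used below have their closures in $G^-\cup\{u\}\cup G^+$, an open interval of length one. So the last inequality in Lemma~\ref{move}(2) holds automatically.

If $\mu$ is separating, then $\alpha_I$ and $\alpha_J$ lie in different components of $S\setminus\mu$. They are disjoint, and their classes are nonzero elements of complementary summands of $H_1(\bar S;\Z/2)$. Lemma~\ref{move}(2) applies.

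Let $\mu$ be nonseparating. We first reduce to the case where neither $[\alpha_I]$ nor $[\alpha_J]$ equals $[\mu]$. Suppose that $[\alpha_I]=[\mu]$, and write $I=(x,y)$. Apply Lemmas~\ref{room} and~\ref{loop} to the corner $(y,u)$ of $\{\alpha_I,\mu\}$. They give $I_1\in\cI^-(u)$ with $\bar I_1\subset(y,u)$, whose arc is disjoint from $\alpha_I$ and has class different from $[\mu]$. Then $I\to I_1$ by Lemma~\ref{move}(2), and we may replace $I$ by $I_1$. If $[\alpha_J]=[\mu]$, the same argument in the corner between $u$ and $J$ gives $J_1\in\cI^+(u)$ with $[\alpha_{J_1}]\neq[\mu]$ and $J_1\to J$. We may replace $J$ by $J_1$.

Now $S\setminus(\mu\cup\alpha_J)$ is connected, and $G^-$ is a corner of $\{\mu,\alpha_J\}$. The ends of these two arcs do not alternate. So their complement contains a curve of class $[\mu]+[\alpha_J]$, namely the curve $z_0$ in the proof of Lemma~\ref{room}. Lemma~\ref{loop} gives $I'\in\cI^-(u)$ with
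\[
\alpha_{I'}\cap\alpha_J=\emptyset,\qquad[\alpha_{I'}]=[\mu]+[\alpha_J].
\]
Both $\alpha_I$ and $\alpha_{I'}$ are nonseparating in $S\setminus\mu$, and both run from the spike of $G^-$ to itself. By change of coordinates in the surface cut along $\mu$, some class $H$ supported in $S_\mu$ carries $\alpha_I$ to $\alpha_{I'}$. By Lemma~\ref{dominate}(2), $Q=D_\mu^NH$ is positive for large $N$. It fixes $\cE(\mu)$ pointwise, so $Q(I)\in\cI^-(u)$.

Write $D_\mu=t_{a^-}t_{a^+}$, where $a^\pm$ is the boundary curve of $S_\mu$ that faces the spike of $G^\pm$. Up to isotopy, $\alpha_{I'}$ misses $a^+$ and $\alpha_J$ misses $a^-$. Therefore
\[
Q(\alpha_I)=t_{a^-}^N(\alpha_{I'})\qquad\text{is disjoint from}\qquad t_{a^-}^N(\alpha_J)=\alpha_J .
\]
In $\bar S$ the class $D_\mu$ is the square of a Dehn twist, so it acts trivially on mod $2$ homology. Hence $[Q(\alpha_I)]=[\mu]+[\alpha_J]\neq[\alpha_J]$. Lemma~\ref{move}(2) gives $Q(I)\to J$, and \eqref{precompose} gives $I\to J$.
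\end{proof}

The surgery in the next proof is the one that Honda, Kazez and Mati\'c use to interpolate between arcs in \cite[Section~5]{HKM1}.

\begin{lemma}\label{chain}
Let $u<v$ be ends of arcs. There are ends $u=u_0<u_1<\dots<u_k=v$ of arcs such that $\cI^+(u_j)\cap\cI^-(u_{j+1})\neq\emptyset$ for $0\leq j<k$.
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be the arcs of $u,v$. We induct on their geometric intersection number $i(\mu,\nu)$.

Suppose that $\mu$ and $\nu$ are disjoint or equal. Let $u_0<\dots<u_k$ be all the points of $\cE(\mu)\cup\cE(\nu)$ in $[u,v]$. If $u_j$ and $u_{j+1}$ belong to different arcs, apply Lemmas~\ref{room} and~\ref{loop} to the corner $(u_j,u_{j+1})$. If they belong to the same arc, say $\mu$, then $(u_j,u_{j+1})$ is a gap of $\mu$. Since $g\geq2$, every component of $S\setminus\mu$ has positive genus, and so contains a curve $z$ with $[z]\notin\{0,[\mu]\}$. Apply Lemma~\ref{loop} with $A=\{\mu\}$. In both cases we obtain a member of $\cI^+(u_j)\cap\cI^-(u_{j+1})$.

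Suppose that $i(\mu,\nu)>0$. Follow the lift of $\mu$ from $\infty$ towards $u$ until it first meets a lift $\tilde\nu$ of $\nu$. The endpoints of $\tilde\nu$ lie on opposite sides of $u$. Turn onto $\tilde\nu$ and follow it to its endpoint $w>u$. Since $\tilde\nu$ does not cross the lift of $\nu$ joining $\infty$ to $v$, we have $w\leq v$.

This path projects to the union of a ray of $\nu$ and an initial ray of $\mu$ whose interior misses $\nu$. The union is a simple proper line, and it straightens to an arc $\lambda$ with $w\in\cE(\lambda)$. Pushing the line off towards the inside of the turn shows that
\[
i(\lambda,\nu)=0,\qquad i(\lambda,\mu)\leq i(\nu,\mu)-1 .
\]
The second inequality shows that $\lambda\neq\nu$, so $u<w<v$. Apply the inductive hypothesis to the pairs $u<w$ and $w<v$, and concatenate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Let $u$ be an end with $\Psi(u)>u$. Take $u=u_0<\dots<u_k=\Psi(u)$ as in Lemma~\ref{chain}, and choose $I_j\in\cI^+(u_j)\cap\cI^-(u_{j+1})$ for $0\leq j<k$. Put $I_k=\Psi(I_0)$, which lies in $\cI^+(u_k)$. Lemma~\ref{cross}, applied at $u_1,\dots,u_k$, gives
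\[
I_0\to I_1\to\dots\to I_k=\Psi(I_0).
\]
So there are a curve $b$ meeting $\alpha=\alpha_{I_0}$ once and a class $P\succeq t_b$ with $P(I_0)=\Psi(I_0)$. The class $\Psi_0=P^{-1}\Psi$ fixes the endpoints of $I_0$. By \eqref{stab}, it is supported in $S_\alpha$.
\end{proof}

\section{Proofs of the main theorems and further remarks}\label{Sec:final}

\subsection{Proofs of Theorems A, B and C}

The constructions above use only standard relations. For the obstructions we quote two facts from \cite[Theorem~A and Section~2]{BMV}, both for $g\geq2$.
\begin{enumerate}
\item[(O1)] In $\Gamma_g^n$ one has $\h(\Delta)<+\infty$ if $n\geq2g-3$, and $\h(\Delta)=-\infty$ if $n>4g+4$.\footnote{We do not use the finite values listed in \cite[Theorem~A]{BMV}. They should be read as maxima over $n\geq 2g-3$, since for $n>2g-2$ the proof given there bounds the length by $8g+4$.}
\item[(O2)] For $k\leq0$, the class $t_\delta^k\in\Gamma_g^1$ has no nonempty positive factorization.
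\end{enumerate}

\begin{proof}[Proof of Theorem~A]
Let $r$ be the number of exponents equal to $1$. Suppose that the length is infinite. Capping off all boundary components except $\delta_i$ and using (O2), we get $k_i\geq1$. If $r\geq2g-3$, capping off the components with $k_i\geq2$ contradicts (O1).

Conversely, suppose that all $k_i\geq1$ and $r\leq2g-4$. Since we can cap off surplus boundary components at the end, it suffices to treat the case where $r=2g-4$ and there are $l\geq1$ further components $\eta_1,\dots,\eta_l$, with exponents $2+m_1,\dots,2+m_l$ and $m_j\geq0$.

Start from the surface of Theorem~\ref{extremal}, and glue to $\varepsilon$ a holed sphere with boundary $\varepsilon,\eta_1,\dots,\eta_l$. Put $E=t_\varepsilon^{-1}t_{\eta_1}\cdots t_{\eta_l}$ and
\[
\Theta=\Theta_gE^2=t_{\delta_1}\cdots t_{\delta_{2g-4}}\,t_{\eta_1}^2\cdots t_{\eta_l}^2 .
\]
Theorem~\ref{extremal} and two applications of Lemma~\ref{split} give, for all $N \geq 0$,
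\[
\Theta\succeq(t_dt_e)^N\,(t_d^{\,l-1}t_{d'}E)\,(t_u^{\,l-1}t_{u'}E)\succeq(t_dt_e)^N\,t_{d_1}\cdots t_{d_l}.
\]
Here $(d,\eta_j,d_j)$ bounds a pair of pants on the side of $d$ opposite to $T$, which we may take to meet $T$ only along $d$. By Lemma~\ref{raise}, $\Theta\,t_{\eta_1}^{m_1}\cdots t_{\eta_l}^{m_l}$ has infinite length.
\end{proof}

\begin{proof}[Proof of Theorem~B]
By Theorem~\ref{reduction} and Lemma~\ref{dominate}(2), we have $\Psi\succeq t_bD_\alpha^{-M}$ for some $M\geq0$, where $b$ meets the nonseparating arc $\alpha$ once. Proposition~\ref{pump} then gives
\[
t_\delta\Psi\succeq t_\delta t_bD_\alpha^{-M}\succeq D_\alpha^N\qquad\text{for all }N\geq0 .
\]
Write $D_\alpha=t_at_{a'}$, and choose a two-holed torus $T\subset S_\alpha$ with $a$ as one boundary curve. The other boundary curve $e$ is homologous to $a$, hence nonseparating in $\Sigma_g^1$. By the last inequality and Lemma~\ref{dominate}(2),
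\[
t_\delta\Psi\succeq(t_at_e)^N\,t_a^{\,n-1}t_{a'}\qquad\text{for all }N\geq0 .
\]
Now pass to $\Sigma_g^n$ and multiply by $E=t_\delta^{-1}\Delta$. Lemma~\ref{split} gives $\Delta\Psi\succeq(t_at_e)^Nt_{a_1}\cdots t_{a_n}$, where $(a,\delta_j,a_j)$ bounds a pair of pants outside $S_\alpha$. Apply Lemma~\ref{raise} with $m_j=k_j-1$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
We use two known facts. First, $\tau(\Phi)$ is the translation number $\lim_{m\to\infty}(\Phi^m(x)-x)/m$ of the action on $\R$ \cite{Ma,IK}. In particular $\tau(\Phi^m)=m\,\tau(\Phi)$ and $\tau(t_\delta\Phi)=\tau(\Phi)+1$. Second, a pseudo-Anosov class is right-veering if and only if $\tau>0$ \cite[Proposition~3.1]{HKM1}.

(1) Put $\Psi=t_\delta^{-1}\Phi$. If $\tau(\Phi)>1$, then $\Psi$ has positive translation number, so $\Psi(x)>x$ for all $x\in\R$. If $\Phi$ is pseudo-Anosov and $\tau(\Phi)\geq1$, then $\Psi^{-1}$ is pseudo-Anosov with $\tau(\Psi^{-1})\leq0$, so it is not right-veering. In both cases Theorem~B applies with $n=k_1=1$. The statement about fillings follows from \cite{LP,AO,Gi}.

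(2) Let $\alpha$ be a nonseparating arc, write $D_\alpha=t_at_{a'}$, and put
\[
\Phi=t_\delta\,t_a^{-(4g+4)}\,t_{a'}^{-1}.
\]
Since $t_\delta^{-1}\Phi$ fixes the ends of $\alpha$, we have $\tau(\Phi)=1$. Suppose that $\Phi$ is a product of right-handed Dehn twists. In $\Gamma_g^1$, every separating twist is positive by the chain relation, so $\Phi$ is positive. Lemma~\ref{split} with $l=4g+5$ then shows that $\Delta=\Phi\cdot t_a^{4g+4}t_{a'}E$ is positive in $\Gamma_g^{4g+5}$. This contradicts (O1).

(3) If $\Phi$ is right-veering, then $\tau(\Phi)>0$, and (1) applies to $\Phi^m$ as soon as $m\,\tau(\Phi)\geq1$. Conversely, if $\Phi^m$ is positive, it is right-veering \cite{HKM1}. Hence $m\,\tau(\Phi)>0$, and $\Phi$ is right-veering.
\end{proof}

\subsection{Further consequences and questions}\label{Sec:further}

By Theorem~C, the monoid of positive classes determines the fractional Dehn twist coefficient. It also shows that no other homogeneous quasimorphism can obstruct positivity by its sign. In genus one, the abelianization of $\Gamma_1^1$ is such an additional obstruction.

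\begin{proposition}
Let $g\geq2$. For every $\Phi\in\Gamma_g^1$ there is a largest integer $k=k(\Phi)$ with $\Phi\succeq t_\delta^k$, and
\[
k(\Phi)\leq\tau(\Phi)\leq k(\Phi)+2 .
\]
Consequently $\tau(\Phi)=\lim_{m\to\infty} k(\Phi^m)/m$. Every homogeneous quasimorphism on $\Gamma_g^1$ that is nonnegative on positive classes is a nonnegative multiple of $\tau$.
\end{proposition}

\begin{proof}
If $\Phi\succeq t_\delta^k$, then $t_\delta^{-k}\Phi$ is right-veering, so $k\leq\tau(\Phi)$. If $k<\tau(\Phi)-1$, then $\Phi\succeq t_\delta^k$ by Theorem~C. Hence $k(\Phi)$ exists and $k(\Phi)+1\geq\tau(\Phi)-1$. The limit formula follows.

A homogeneous quasimorphism $q$ is additive on commuting elements. If it is nonnegative on positive classes, then $q(t_\delta)\geq0$ and $m\,q(\Phi)\geq k(\Phi^m)\,q(t_\delta)$ for all $m\geq1$. In the limit, $q(\Phi)\geq q(t_\delta)\,\tau(\Phi)$. Applying this to $\Phi^{-1}$ gives equality.
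\end{proof}

For $n\geq2$, large twisting at every boundary component does not suffice for positivity, because of the capping obstruction; compare \cite{Bal}. Let $\gamma$ bound a pair of pants with $\delta_1$ and $\delta_2$. The class $\Delta^kt_\gamma^{-k-1}$ has fractional Dehn twist coefficient $k$ at every boundary component. Capping off all components but $\delta_1$ turns it into $t_{\delta_1}^{-1}$, so it has no positive factorization. We do not know whether this is the only obstruction.

\begin{question}
Given $g,n\geq2$, is there a constant $C$ with the following property? If $\Phi\in\Gamma_g^n$, and every class obtained from $\Phi$ by capping off a proper subset of the boundary components, has all of its fractional Dehn twist coefficients greater than $C$, then $\h(\Phi)=+\infty$.
\end{question}

Theorem~A decides when a boundary multitwist has infinite length, but it does not compute the length in the remaining cases.

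\begin{question}
Suppose that all $k_i\geq1$ and at least $2g-3$ of them equal $1$. For which exponents is $t_{\delta_1}^{k_1}\cdots t_{\delta_n}^{k_n}$ positive, and what is its length?
\end{question}

\begin{thebibliography}{HKM2}

\bibitem[AO]{AO} S. Akbulut and B. Ozbagci, \emph{Lefschetz fibrations on compact Stein surfaces}, Geom. Topol. 5 (2001).

\bibitem[Bal]{Bal} J. A. Baldwin, \emph{Capping off open books and the Ozsv\'ath--Szab\'o contact invariant}, J. Symplectic Geom. 11 (2013).

\bibitem[Bay]{Bay} R. \.{I}. Baykur, \emph{Small symplectic Calabi--Yau surfaces and exotic 4-manifolds via genus-3 pencils}, arXiv:1511.05951.

\bibitem[BH]{BH} R. \.{I}. Baykur and N. Hamada, \emph{Sections, pseudosections, and multisections of Lefschetz fibrations}, arXiv:2610.01776.

\bibitem[BKM]{BKM} R. \.{I}. Baykur, M. Korkmaz and N. Monden, \emph{Sections of surface bundles and Lefschetz fibrations}, Trans. Amer. Math. Soc. 365 (2013).

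\bibitem[BMV]{BMV} R. \.{I}. Baykur, N. Monden and J. Van Horn-Morris, \emph{Positive factorizations of mapping classes}, Algebr. Geom. Topol. 17 (2017), 1527--1555; arXiv:1412.0352.

\bibitem[BV1]{BV1} R. \.{I}. Baykur and J. Van Horn-Morris, \emph{Families of contact 3-manifolds with arbitrarily large Stein fillings}, with an appendix by S. Lisi and C. Wendl, J. Differential Geom. 101 (2015).

\bibitem[BV2]{BV2} R. \.{I}. Baykur and J. Van Horn-Morris, \emph{Topological complexity of symplectic 4-manifolds and Stein fillings}, J. Symplectic Geom. 14 (2016).

\bibitem[CH]{CH} V. Colin and K. Honda, \emph{Reeb vector fields and open book decompositions}, J. Eur. Math. Soc. 15 (2013).

\bibitem[DKP]{DKP} E. Dalyan, M. Korkmaz and M. Pamuk, \emph{Arbitrarily long factorizations in mapping class groups}, Int. Math. Res. Not. (2015), no.~19, 9400--9414.

\bibitem[EMV]{EMV} H. Endo, T. E. Mark and J. Van Horn-Morris, \emph{Monodromy substitutions and rational blowdowns}, J. Topol. 4 (2011).

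\bibitem[EV]{EV} J. B. Etnyre and J. Van Horn-Morris, \emph{Monoids in the mapping class group}, Geom. Topol. Monogr. 19 (2015), 319--365.

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Ge]{Ge} S. Gervais, \emph{A finite presentation of the mapping class group of a punctured surface}, Topology 40 (2001).

\bibitem[Gi]{Gi} E. Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol.~II.

\bibitem[HKM1]{HKM1} K. Honda, W. H. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem[HKM2]{HKM2} K. Honda, W. H. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary II}, Geom. Topol. 12 (2008); arXiv:math/0603626.

\bibitem[IK]{IK} T. Ito and K. Kawamuro, \emph{Essential open book foliations and fractional Dehn twist coefficient}, Geom. Dedicata 187 (2017); arXiv:1208.1559.

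\bibitem[KO]{KO} M. Korkmaz and B. Ozbagci, \emph{On sections of elliptic fibrations}, Michigan Math. J. 56 (2008).

\bibitem[LP]{LP} A. Loi and R. Piergallini, \emph{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent. Math. 143 (2001).

\bibitem[Ma]{Ma} A. V. Malyutin, \emph{Twist number of (closed) braids}, St. Petersburg Math. J. 16 (2005).

\bibitem[PV]{PV} O. Plamenevskaya and J. Van Horn-Morris, \emph{Planar open books, monodromy factorizations and symplectic fillings}, Geom. Topol. 14 (2010).

\bibitem[Po]{Po} P. Portilla Cuadrado, \emph{Positive factorizations of pseudoperiodic homeomorphisms}, Math. Ann. 379 (2021).

\bibitem[SW]{SW} H. Short and B. Wiest, \emph{Orderings of mapping class groups after Thurston}, Enseign. Math. 46 (2000).

\end{thebibliography}

\end{document}
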